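\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\newcommand{\be}{\mathbf e}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\title[Blow-up for all energy supercritical odd powers]{Blow-up for the defocusing nonlinear Schr\"odinger equation with any energy supercritical odd power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq3$ and every odd integer $p>1+\frac4{d-2}$, we construct Schwartz initial data for which the solution of $i\partial_tu+\Delta u-|u|^{p-1}u=0$ on $\R^d$ blows up in finite time. Among odd powers this range is optimal. It contains the septic equation in dimension three, the quintic equation in dimension four and the cubic equation in dimension five. The $L^\infty$ norm grows like $(T-t)^{-(1+\beta)/(p-1)}$, with $\beta>0$ as small as desired. The singularity is produced by a cascade of resonant four-wave interactions, whose instabilities are suppressed by weak incoming waves of very high frequency. No computer assistance is needed.
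\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p\geq3$ be an odd integer. This paper concerns the Cauchy problem for
\begin{equation}\label{eq:nls}
i\partial_tu+\Delta u-|u|^{p-1}u=0,\qquad (t,x)\in[0,T)\times\R^d .
\end{equation}
The critical Sobolev exponent is $s_c=\frac d2-\frac2{p-1}$. The equation is energy supercritical when $s_c>1$, that is, when
\begin{equation}\label{eq:super}
d\geq3,\qquad p>1+\frac4{d-2}.
\end{equation}
So far, singularities have been found only for special pairs $(d,p)$. We show that they occur for all of them.

\begin{thm}\label{thm:blowup}
Let $p$ be odd and assume \eqref{eq:super}. There are arbitrarily small $\beta>0$ with the following property. For some $u_0\in\mathcal S(\R^d;\mathbb C)$, the solution of \eqref{eq:nls} with datum $u_0$ has a finite maximal time of existence $T$. It belongs to $C([0,T);\mathcal S(\R^d))$, and
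\begin{equation}\label{eq:rate}
\|u(t)\|_{L^\infty}\simeq(T-t)^{-\frac{1+\beta}{p-1}},\qquad
\|u(t)\|_{\dot H^{s_c}}\gtrsim(T-t)^{-\frac{\beta}{p-1}}\qquad\text{as }t\uparrow T .
\end{equation}
\end{thm}

\begin{rem}
For odd $p$, condition \eqref{eq:super} fails only if $d\leq2$ or $(d,p)\in\{(3,3),(3,5),(4,3)\}$. In these cases Schwartz data give global solutions \cite{GV,CKSTT08,RV}. Thus, for odd $p$, \emph{some Schwartz solution of \eqref{eq:nls} blows up in finite time if and only if $s_c>1$}.
\end{rem}

\begin{rem}
The closest earlier result is due to Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS}, who treat $(d,p)\in\{(3,27),(4,9),(5,7)\}$. Their data are radial and compactly supported, and their solutions are asymptotically self-similar. We do not obtain these three properties: our solutions are of type II, and they rely on waves arriving from arbitrarily far away. We also do not treat powers for which the nonlinearity is not smooth.
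\end{rem}

\subsection{Historical background}

Bourgain \cite{Bourgain} raised the problem of global existence of classical solutions in the range \eqref{eq:super}. In many cases an a priori bound in $\dot H^{s_c}$ is known to imply scattering \cite{KV}. Tao \cite{Tao18} proved blow-up in the whole supercritical range for defocusing \emph{systems}, with a specially designed potential and a smooth force. For the scalar equation, the first singularities were constructed by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} from imploding compressible flows, for $(d,p)\in\{(5,9),(6,5),(8,3),(9,3)\}$. A non-radial version for $(8,3)$ is in \cite{CGSS}. That mechanism requires $d\geq5$. Dimensions three and four were reached in \cite{BCGS} through computer-assisted self-similar profiles. The preprint \cite{OAI} gives open sets of blow-up data on $\mathbb T^{12}$ for arbitrarily large odd powers. For the wave equation, see \cite{CIP,SWZ}.

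Our construction uses neither a self-similar profile nor a fluid limit, but it borrows several known ideas. The transfer of energy along resonant rectangles is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT10}; see also \cite{CF,Chen}. The ansatz is that of multiphase geometric optics \cite{CDS}. Slow passage through a resonance, as a means of converting or amplifying a wave, is familiar in physics \cite{Rosenbluth,FS}. A configuration that builds a smaller and faster copy of itself is the blow-up mechanism of \cite{Tao16}. The amplification of tiny seeds supplied by a smooth force appears in \cite{CM}. Finally, leaving a positive defect in an equation and filling it with the average of fast oscillations is the principle of convex integration \cite{DS}.

\subsection{Strategy of the proof}

We first construct an approximate solution whose error vanishes to infinite order at time $T$. We then find an exact solution close to it.

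The approximate solution goes through infinitely many stages. After rescaling, each stage starts with $J$ wave packets that overlap in a ball of unit size and have wave vectors and intensities of unit size. Weak quadratic phases keep every resonant rectangle detuned, except near one prescribed time. There are two kinds of interaction. In a \emph{transfer}, a weak wave $k_1$ meets two stronger waves $k_2,k_3$ and is converted completely into $k_1+k_2-k_3$, while the same mass passes from $k_2$ to $k_3$. In an \emph{amplification}, two waves create a new pair from an exponentially small seed, in a region of our choice.

Let $L$ be large. With about $\rho$ transfers we can raise the intensity of one wave to $\rho$. With about $L^2$ such intense waves we can accelerate another intense wave to speed $L$. Four fast waves are produced in this way, and they leave everything else behind. Amplifications then cut them into $J$ packets of size $1/L$, all aimed at one point, where the next stage begins. Scaling requires $\rho\simeq L^{4/(p-1)}$, so $J\simeq L^{2+4/(p-1)}$. There is room for the small packets if $J\ll L^d$. This holds for large $L$ exactly when \eqref{eq:super} does.

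The cascade is very unstable, and the bound given by Gronwall's inequality grows much faster than the error decays. However, apart from a real potential, the linearization at $v$ applied to $e$ consists of the single term $(p-1)\re(\bar ve)|v|^{p-3}v$. A weak and very fast wave $w$ contributes, on average, a multiple of $|w|^2|v|^{p-3}v$. We choose incoming waves whose intensity cancels the former term, and then $e$ obeys an equation that conserves $L^2$. An intensity is nonnegative, so we leave room for it by building the cascade for an equation with an extra term proportional to $\ve(t)|v|^{p-3}v$. Here $\ve>0$ vanishes to infinite order at $T$, which makes the incoming waves sum to a Schwartz function.

\section{Profile equation and wave interactions}\label{sec:profile}

Write
\[
F(z)=|z|^{p-1}z,\qquad G(z)=\partial_z\partial_{\bar z}F(z)=\tfrac{p^2-1}4|z|^{p-3}z,
\]
and let $B(R)$ be the closed ball of radius $R$ about the origin. In the variables of the $n$-th stage, the equation to be solved approximately is
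\begin{equation}\label{eq:rescaled}
i\partial_tu+\hbar\Delta u=gF(u)+g\tilde\ve(t)G(u),\qquad g=2^n,\quad\hbar=g^{-10}.
\end{equation}
The real function $\tilde\ve$ is a parameter, of size $\cO(g^{-20d})$ in the notation below. All estimates are uniform in this parameter.

We work with families $f=(f_n)_{n\geq n_0}$ of smooth functions on $I\times\R^d$, where the bounded interval $I$ may depend on $n$. Fix $c=1/20$ and a sufficiently small absolute constant $\gamma>0$. Each interval carries an exponent $\theta\in\{2/3,1,1+\gamma\}$, equal to $1$ unless stated otherwise. We write $f=\cO(g^\nu)$ if
\[
|\partial_t^r\partial_x^\alpha f|\leq C_{r,\alpha,\delta}\,g^{\nu+\theta r+\gamma|\alpha|+\delta}\qquad\text{for all }r,\ \alpha\text{ and }\delta>0 .
\]
A family is \emph{negligible} if this holds for every $\nu$. It is \emph{tame} if it and each of its derivatives is $O(g^\delta)$ for every $\delta>0$. Until Subsection~\ref{subsec:assembly}, identities are understood modulo negligible families, as in Colombeau's algebras \cite{Colombeau}.

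The quotient is complete for the ultrametric $\exp(\inf\nu)$. Indeed, a series whose orders tend to $-\infty$ can be summed as in Borel's lemma, by omitting its $i$-th term for $n<n_i$, with $n_i$ increasing rapidly. This preserves supports. Hence a self-map of a ball which lowers the order of differences by a fixed positive amount has a unique fixed point. This is what \emph{contraction} means below. Note that a contraction may involve derivatives of the unknown.

Orders add under multiplication. The operators $\partial_x$ and $\partial_t$ cost $g^\gamma$ and $g^\theta$, and integration in time gains $|I|$ if $|I|\geq g^{-\theta}$. Composition with a tame function preserves $\cO(1)$. These rules hold also for differences, and pass to fixed points depending on parameters. A remainder that depends on some data is called \emph{small} if it is $\cO(g^{-c})$ and changes by $\cO(g^{\nu-c})$ when the data change by $\cO(g^\nu)$. Our remainders are built from the operations just listed, so their difference estimates follow from their size estimates with a loss $g^{C\gamma}$, where $C$ is absolute. The margins in the exponents absorb this loss.

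A \emph{wave} consists of three objects:
\begin{itemize}
\item a vector $k\in\R^d$ independent of $n$, for which we set $D_k=\partial_t+2k\cdot\nabla$;
\item a real polynomial $q(t,x)$ of degree at most two, with coefficients $O(g^2)$ and $D_kq=0$;
\item a \emph{tube} $E$, which is a closed ball moving with velocity $2k$.
\end{itemize}
We allow the radii to increase by $o(1)$ finitely many times. In particular, tubes may be regarded as being at rest on intervals of length $o(1)$. Given finitely many waves $(k_j,q_j,E_j)$, a \emph{harmonic} is an integer vector $m$ with $\sum m_j=1$. The unit harmonics are denoted by $e_j$. We seek
\begin{equation}\label{eq:ansatz}
u=\sum_mU_m(t,x)e^{im\cdot\phi},\qquad
\phi_j=\frac{k_j\cdot x-|k_j|^2t}{\hbar}+q_j+gS_j(t,x),
\end{equation}
with $S_j$ real. The orders of the $U_m$ tend to $-\infty$ as $|m|\to\infty$, and $U_m$ is supported in $\bigcap_{m_j\neq0}E_j$. The Fourier coefficients $F_m(U)$ and $G_m(U)$ of $F(u)$ and $G(u)$, computed with the $\phi_j$ as independent angles, have the same two properties. Harmonics whose support is empty throughout $I$ are discarded, and $S_j$ matters only near $E_j$. Put
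\begin{gather*}
k_m=\sum m_jk_j,\qquad D_m=D_{k_m},\qquad \Omega_m=|k_m|^2-\sum m_j|k_j|^2,\qquad\omega_j=-D_{k_j}S_j,\\
\Lambda_m=\hbar^{-1}\Omega_m+D_m(m\cdot q),\qquad
d_m=g^{-1}\Lambda_m+2\sum m_j(k_m-k_j)\cdot\nabla S_j .
\end{gather*}
We call $\Lambda_m$ the \emph{detuning}, and we call $m$ \emph{resonant} if $\Omega_m=0$. Otherwise $|\Lambda_m|\simeq g^{10}$ on bounded sets. Inserting \eqref{eq:ansatz} in \eqref{eq:rescaled}, we obtain the profile equation
\begin{equation}\label{eq:profile}
iD_mU_m=g(d_m-m\cdot\omega)U_m+gF_m(U)+\mathcal E_m,
\end{equation}
where $\mathcal E_m=-\hbar\bigl(\nabla+i\nabla(m\cdot(q+gS))\bigr)^2U_m+g\tilde\ve G_m(U)$ is $\cO(g^{-5})$ for $U,S=\cO(1)$.

A \emph{state} is a list $(b_j,S_j)$ of functions of $x$, each of them tame up to $\cO(g^{-c})$, with $b_j$ bounded and supported in $E_j$. It prescribes $U_{e_j}=b_j$ and $S_j$ at a given time. We call $|b_j|^2$ the \emph{intensity} and write $|b|^2=(|b_j|^2)_j$. The next lemma allows us to join solutions on adjacent intervals.

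\begin{lem}\label{lem:match}
Let two solutions of \eqref{eq:profile} with the same waves be defined up to, or from, a time $t_*$. Let $\mathcal P$ be a finite set of harmonics. Suppose that the following bounds hold at $t=t_*$ for both solutions, with all derivatives and with $\theta=1+\gamma$:
\[
U=\cO(1),\quad\nabla_{t,x}S=\cO(g^\gamma),\quad
\Lambda_m=\cO(g^{1+\gamma})\ \ (m\in\mathcal P),\quad
\Lambda_m^{-1}=\cO(g^{-6/5})\ \ (m\notin\mathcal P).
\]
If $S$ and $(U_m)_{m\in\mathcal P}$ agree at $t_*$, then all $U_m$ agree at $t_*$.
\end{lem}

\begin{proof}
Consider only Taylor series in $t-t_*$. Replacing the second profile $U'_m$ by $U'_me^{igm\cdot(S'-S)}$, we may assume that the phases coincide. Suppose $U-U'=\cO(g^\nu)$. For $m\notin\mathcal P$, division of \eqref{eq:profile} by $g(d_m-m\cdot\omega)$ gives $U_m-U_m'=\cO(g^{\nu-1/10})$. For $m\in\mathcal P$, the difference vanishes at $t_*$, and \eqref{eq:profile} expresses $g^{-\theta}\partial_t(U_m-U_m')$ through $U-U'$, without time derivatives and without increasing the order. Induction on the number of time derivatives gives the same improvement. Hence $U-U'$ is negligible.
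\end{proof}

\subsection{Free flight}

Away from resonance, the waves affect only each other's phases.

\begin{lem}\label{lem:flight}
Suppose that on $I$ every non-unit harmonic satisfies $\Lambda_m^{-1}=\cO(g^{-19/15})$ and $\partial_t\Lambda_m^{-1}=\cO(g^{-13/15})$. Then every initial state is attained by a solution on $I$ whose non-unit harmonics are small. Up to small terms, $b_j=U_{e_j}$ and $S_j$ are given by
\[
D_{k_j}b_j=0,\qquad D_{k_j}S_j=-\omega_j^0(|b|^2),
\]
where the $\omega^0_j$ are fixed real polynomials.
\end{lem}

\begin{proof}
We have $d_m^{-1}=\cO(g^{-4/15})$. Start from $\cU_{e_j}=b_j$ and $\cU_m=0$ otherwise. Define $\omega_j$ by $F_{e_j}(\cU)=\omega_jb_j$, and replace each non-unit $\cU_m$ by $d_m^{-1}((m\cdot\omega)\cU_m-F_m(\cU))$. Repeat this ten times, and let $\omega$ correspond to the final $\cU$. By induction, $\cU_m$ is the product of $\prod b_j^{m_j}$, with negative powers read as powers of $\bar b_j$, and a real polynomial in the intensities and the $d_{m'}^{-1}$. Hence $\omega_j$ is a real polynomial in these quantities, and $\omega_j=\omega^0_j(|b|^2)+\cO(g^{-4/15})$.

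Set $U=\cU+V$ with $V_{e_j}=0$, and take $Y_j=D_{k_j}b_j$ and $V$ as unknowns. Given $Y$, we find $b$ by integration. We then solve $D_{k_j}S_j=-\omega_j$, which is a contraction because $\nabla S$ enters only through $d_m^{-1}$. The remaining equations are
\begin{equation}\label{eq:correction}
\begin{aligned}
iY_j&=g\bigl[F_{e_j}(\cU+V)-F_{e_j}(\cU)\bigr]+\cO(g^{-1}),\\
(d_m-m\cdot\omega)\,gV_m&=iD_m\cU_m+iD_mV_m-g\bigl[F_m(\cU+V)-F_m(\cU)\bigr]+\cO(g^{-1}).
\end{aligned}
\end{equation}
Eliminating $\partial_tb$ and $\partial_tS$ by their transport equations gives $D_m\cU_m=\cO(g^{2/15})+\cO(1)Y$. Thus the second line gives $gV$ as $\cO(g^{-2/15})$ plus terms in $(Y,gV)$ with a gain $g^{-2/15+C\gamma}$. Substituting this in the first line yields a contraction on the ball $(Y,gV)=\cO(g^{-1/10})$.
\end{proof}

\subsection{Transfer}

Four waves form a \emph{quartet} with time $t_0$ and rate $\kappa$ if their vectors are distinct and
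\begin{equation}\label{eq:quartet}
k_4=k_1+k_2-k_3,\qquad(k_1-k_3)\cdot(k_2-k_3)=0,\qquad q_1+q_2-q_3-q_4=\kappa(t-t_0)^2 .
\end{equation}
Suppose that waves $1,2,3$ belong to our list and wave $4$ does not. The harmonic $m_*=e_1+e_2-e_3$ is resonant and has detuning $2\kappa(t-t_0)$. Put $a_j=U_{e_j}$, $a_4=U_{m_*}$, $\sigma=d_{m_*}$ and $\omega_4=m_*\cdot\omega$. Assume that all other harmonics satisfy
\begin{equation}\label{eq:far}
\Lambda_m^{-1}=\cO(g^{-5/3}).
\end{equation}
If $\omega=\cO(g^{1/3})$, a contraction determines them from $(a,S)$, and they are $\cO(g^{-2/3})$. Equation \eqref{eq:profile} reduces to
\begin{equation}\label{eq:four}
i\partial_ta_j=g\bigl[\partial_{\bar a_j}(H+\sigma|a_4|^2)-\omega_ja_j\bigr]+\cO(g^{1/3}),
\end{equation}
where the transport terms are part of the remainder. Here $H$ is the average over the angles of $\frac2{p+1}|\sum_{j\neq4}a_je^{i\phi_j}+a_4e^{im_*\cdot\phi}|^{p+1}$.

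Averaging first over the waves outside the quartet gives $H=\sum_{l\leq(p+1)/2}c_lH_l$. The coefficients $c_l\geq0$ depend only on the intensities of those waves, and the top one is positive. The function $H_l$ is the average of the $2l$-th power of the modulus of the quartet alone. It is a homogeneous polynomial of degree $l$ in $|a_1|^2,\dots,|a_4|^2$ and $X=\re(a_1a_2\bar a_3\bar a_4)$, where $X$ has degree two. For $l\geq2$ and $a_1=a_4=0$, the derivative $\partial_XH_l$ contains every monomial of degree $l-2$ in $|a_2|^2,|a_3|^2$ with a positive coefficient. Let $\varrho=\max(|a_2|^2,|a_3|^2)$ and $\Gamma_*=\sum_{l\geq2}c_l\varrho^{l-2}$. If $|a_1|^2+|a_4|^2\ll\varrho$, it follows that
\begin{equation}\label{eq:H}
\partial_XH\simeq\Gamma_*,\qquad|\partial^\alpha H|\lesssim\Gamma_*\varrho^{2-\deg\alpha}\quad\text{if }\deg\alpha\geq2,
\end{equation}
for derivatives in the four intensities and $X$. The constants depend only on $p$. This is why the constant $\eta$ below does not depend on the number of waves.

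\begin{lem}\label{lem:transfer}
There is $\eta=\eta(p)>0$ with the following property. Let $\kappa=g^{5/3}$ and $I=\{|t-t_0|\leq g^{-2/5}\}$, with $\theta=2/3$, and assume \eqref{eq:far}. Suppose that on a fixed neighborhood of $E_1$ the initial state satisfies $|b_2|,|b_3|\geq1/2$ and $|b_1|^2\leq\eta\min(|b_2|^2,|b_3|^2)$. Then this state is attained by a solution on $I$. At the end of $I$, replace wave $1$ by wave $4$, whose tube starts from $E_1$. With $u_j=b_j/|b_j|$, the final state is given up to small terms by
\[
b_4'=b_1u_2\bar u_3,\quad b_2'=u_2\sqrt{|b_2|^2-|b_1|^2},\quad b_3'=u_3\sqrt{|b_3|^2+|b_1|^2},\quad S_4'=S_1+S_2-S_3,
\]
everything else being unchanged. At both ends, Lemma~\ref{lem:match} applies with $\mathcal P$ the set of unit harmonics.
\end{lem}

\begin{proof}
Near $E_1$, use the symplectic coordinates
\[
\psi=\Bigl(a_1,\ a_4\frac{\bar a_2a_3}{|a_2a_3|}\Bigr),\qquad
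B_2=\frac{a_2}{|a_2|}\sqrt{|a_2|^2+|a_4|^2},\qquad B_3=\frac{a_3}{|a_3|}\sqrt{|a_3|^2-|a_4|^2},
\]
and $B_j=a_j$ for the waves outside the quartet. Away from $E_1$ we have $\psi=0$ and $B_j=a_j$. Now $H$ is a function of $I_j=|B_j|^2$ and of $|\psi_1|^2$, $|\psi_2|^2$, $\re\psi_1\bar\psi_2$. Choose $\omega_j=\partial_{I_j}H$ for $j\neq1,4$. Then \eqref{eq:four} becomes
\[
\partial_tB_j=\cO(g^{1/3}),\qquad i\partial_t\psi=g(\sH-\omega_1)\psi+\cO(g^{1/3}),\qquad
\sH=\begin{pmatrix}h&\Gamma\\\Gamma&h'+\sigma\end{pmatrix},
\]
where $h,h',\Gamma$ are real and do not depend on $\sigma$. By \eqref{eq:H}, $\Gamma\simeq\Gamma_*\sqrt{I_2I_3}$, and the derivatives of $h,h',\Gamma$ in the three quadratic variables are $O(\Gamma/\min(I_2,I_3))$.

Let $v=(\cos\chi,\sin\chi)$ and $v^\perp=(-\sin\chi,\cos\chi)$. The vector $v$ is an eigenvector of $\sH$ at $\psi=|\psi|v$ if
\[
2\Gamma\cos2\chi+(\sigma+h'-h)\sin2\chi=0 .
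\]
The left side changes sign on $[0,\pi/2]$, and its $\chi$-derivative at a zero is $-4\Gamma/\sin2\chi+O(\eta\Gamma)$. For small $\eta$ there is therefore a unique zero $\chi(\sigma,|\psi|^2,(I_j))$. It is smooth in $\arctan\sigma\in[-\pi/2,\pi/2]$ and in the other variables, and it goes from $0$ at $\sigma=-\infty$ to $\pi/2$ at $\sigma=+\infty$.

Write $\psi=B_1v+B_4v^\perp$ and choose $\omega_1=v\cdot\sH v=\sigma\sin^2\chi+\cO(1)$. The equation for $\psi$ is equivalent to
\begin{align*}
i\partial_tB_1&=(g\,v\cdot\sH v^\perp+i\partial_t\chi)B_4+\cO(g^{1/3}),\\
(v^\perp\cdot\sH v^\perp-\omega_1)B_4+(v\cdot\sH v^\perp)B_1&=ig^{-1}(\partial_tB_4+B_1\partial_t\chi)+\cO(g^{-2/3}).
\end{align*}
The quantity $v\cdot\sH v^\perp$ vanishes at $B_4=0$. The linearization in $B_4$ of the last left side is $-2\Gamma/\sin2\chi+O(\eta\Gamma)$. Its inverse is bounded with all derivatives, uniformly in $\sigma$. Since $\theta=2/3$, a contraction gives $B_4=\cO(g^{-1/3})$. Hence $\partial_tB_j=\cO(g^{1/3})$ for all $j\neq4$. Also $\omega=\cO(g^{4/15})$, because $\sigma=\cO(g^{4/15})$. Integration over $I$ gains $g^{-2/5}$, so the integral equations for $(B,S)$ form a contraction, and these unknowns change by $\cO(g^{-1/15})$. At the initial time $\chi=\cO(g^{-4/15})$. The conditions $a_j=b_j$ thus read $B_j=b_j+\cO(g^{-4/15})$, and we include them in the contraction.

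At the final time $\pi/2-\chi=\cO(g^{-4/15})$, which gives the stated amplitudes. We take $\phi_4=\phi_1+\phi_2-\phi_3$ as an angle in place of $\phi_1$. This means $S_4=S_1+S_2-S_3+\kappa(t-t_0)^2/g$, and the last term is $\cO(g^{-2/15})$. Finally, $\omega_1=\cO(1)$ at the initial time, and $D_{k_4}S_4=\sigma\cos^2\chi+\cO(1)=\cO(1)$ at the final time. At both times all non-unit detunings are $\gtrsim g^{19/15}$, so Lemma~\ref{lem:match} applies.
\end{proof}

\subsection{Amplification}

We first study the ordinary differential equation
\begin{equation}\label{eq:ode}
i\,\frac{da}{ds}=\partial_{\bar a}(H+\sigma|a_4|^2),\qquad\sigma=\pm s/\mu,\qquad\mu\gg1 .
\end{equation}
It conserves $|a_1|^2+|a_4|^2$, $|a_2|^2+|a_4|^2$, $|a_3|^2-|a_4|^2$ and the intensities outside the quartet. For large $|\sigma|$ we average over the rotation of $a_4$. Successive Lie transforms, generated by $\sigma^{-r}$ times polynomials of mean zero, remove the dependence on this angle to every order. Borel summation gives a symplectic map $a=\Psi_\sigma(B)=B+O(1/\sigma)$, smooth in $(B,1/\sigma)$ uniformly in $\mu$, which turns \eqref{eq:ode} into
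\begin{equation}\label{eq:normal}
i\,dB_j/ds=\bigl(\bar\omega_j(|B|^2,1/\sigma)+\delta_{j4}\sigma\bigr)B_j+O(|\sigma|^{-\infty}),
\end{equation}
with $\bar\omega_j$ real and smooth. The map preserves the conserved quantities and commutes with the rotations that they generate. It is the identity on $\{B_3=B_4=0\}$, where components $3$ and $4$ of the remainder vanish. Hence the estimates persist in logarithmic coordinates as long as $|B_3|\simeq|B_4|$.

\begin{lem}\label{lem:ode}
After decreasing $\eta(p)$, there are absolute constants $c_0>0$ and $\varkappa_-<\varkappa_+$ such that the following holds. Let $\rho=(\rho_j)_{j\neq3,4}$ vary in a compact set of positive vectors with $\rho_1\leq\eta\rho_2$, and let $\varkappa\in[\varkappa_-,\varkappa_+]$. For large $\mu$ there are functions $A(s;\rho,\varkappa)$ with $|A_3|=|A_4|>0$ and with $|A_j|^2\to\rho_j$, $j\neq3,4$, as $s\to-\infty$. They solve \eqref{eq:ode}, with $\sigma$ modified only at times when $|A_3|\leq e^{-\mu/C}$. Moreover:
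\begin{enumerate}
\item[(i)] In the coordinates $\log a_j$, the linearized flow from $s'$ to $s\geq s'$ is bounded by $e^{o(\mu)}(1+|s|+|s'|)^C$. The derivatives of order $r\geq1$ of this flow and of $\log A$, in the times and parameters, are bounded by $e^{o(\mu)}(1+|s|+|s'|)^{Cr}$.
\item[(ii)] The limit $Z(\rho,\varkappa)=\lim_{s\to\infty}|A_3|^2$ exists and lies in $(0,\rho_1/2)$. Every derivative of $\log Z$ is bounded by $e^{o(\mu)}$.
\item[(iii)] We have $Z\geq c_0\rho_1$ for $\varkappa=\varkappa_-$, and $\sup_s|A_3|\leq e^{-\mu/C}$ for $\varkappa=\varkappa_+$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: reduction.} Put $|a_3|^2=|a_4|^2=\rho_1z$, and let $\varphi$ be the argument of $a_1a_2\bar a_3\bar a_4$. By \eqref{eq:H}, for $z\leq1/2$ the function $H$ is an affine function of $z$ plus
\[
\Gamma_0\rho_1z\,k(z,\varphi),\qquad k=\sqrt{1-z}\cos\varphi+z\,r(z,\cos\varphi),
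\]
where $\Gamma_0\simeq\Gamma_*\sqrt{\rho_1\rho_2}$ and $\|r\|_{C^3}\lesssim\sqrt\eta$. We change $\sigma$ and $s$ affinely, multiply $\mu$ by $\Gamma_0^2$, and translate $\varphi$ by $\pi$ or reflect it if necessary. Then $\dot\sigma=1/\mu$, and the reduced system has Hamiltonian $y=z(\sigma-k)$:
\[
\dot z=zk_\varphi,\qquad\dot\varphi=\sigma-k-zk_z,\qquad\dot y=z/\mu .
\]
For small $\eta$ we have $-2\leq k\leq1-z/4$ and $|\dot z|\leq2z$.

Replace $\sigma$ in $y$ by a smooth nondecreasing function $\sigma^\sharp$, equal to $0$ for $\sigma\leq-1/2$ and to $\sigma$ for $\sigma\geq1/2$. For $\sigma\leq-1/2$ the system is autonomous, with a saddle at $(z,\varphi)=(0,-\pi/2)$. We take the orbit on its unstable manifold with $\log z=-\mu\varkappa$ at $\sigma=-1/2$. Along it $y\geq0$. Set
\[
\Phi(\sigma)=\int_{-1/2}^\sigma\sqrt{1-(\sigma^\sharp)^2},\qquad\varkappa_-=\Phi(0.99),\qquad\varkappa_+=\Phi(1)+1 .
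\]

\emph{Step 2: the orbit.} Fix $\delta\in(0,1/300]$ and then a small $z_\delta>0$. As long as $z\leq z_\delta$ and $\sigma\leq1-\delta$, the angle follows the attracting zero of $\sigma^\sharp-\cos\varphi$. Thus $z$ increases and, for $\sigma\geq-1/2$,
\[
\varphi=-\arccos\sigma^\sharp+O_\delta(z+1/\mu),\qquad\log z=\mu(\Phi(\sigma)-\varkappa)+O_\delta(1).
\]
This growth phase ends at some $\sigma_0\geq0.99-o(1)$. In particular, $z$ is exponentially small where $\sigma$ was modified. For $\sigma\geq0.98$, the inequalities $z<0.16$ and $y<0.16(\sigma-0.97)$ persist together. Indeed, the first gives the second by integration, while $z=0.16$ would imply $y\geq0.16(\sigma-0.96)$.

Suppose $\sigma_0\leq1-2\delta$, so that $z=z_\delta$ at $\sigma_0$. For $\sigma_0\leq\sigma\leq1-\delta$ and $z\leq z_\delta$,
\[
\ddot z=z\bigl(1-\sigma\cos\varphi+O(z)\bigr)\geq\delta z/2,\qquad z\geq y/3 .
\]
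Hence the orbit returns to $\{z\geq z_\delta\}$ within a time $C_\delta\log(1/y)$. In the unit of time following a visit, $y$ increases by at least $c_\delta/\mu$. So $N$ such visits take a time at most $C_\delta\sum_{i\leq N}\log(C_\delta\mu/i)$. This is less than $\delta\mu$ if $N$ is a small multiple of $\mu$. We conclude that $y\geq c_\delta$ at $\sigma_1:=\sigma_0+\delta$, with a new $c_\delta>0$. If instead $\sigma_0>1-2\delta$, put $\sigma_1=1+\delta$. In both cases $\sigma_1-\sigma_0\leq3\delta$, and
\begin{equation}\label{eq:good}
c_\delta\leq y/z=\sigma-k\leq C_\delta\qquad\text{for }\sigma_1\leq\sigma\leq1/\delta .
\end{equation}
On this last interval $y$ and $z$ therefore vary by bounded factors.

Since $dy/d\sigma=y/(\sigma-k)$, the quotient $y/(\sigma+2)$ increases, and $y/(\sigma-1)$ decreases for $\sigma>1$. They bound $z$ from below and from above. This gives the limit $Z$ and, with $\delta=1/300$, both claims in (iii).

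\emph{Step 3: the linearized flow.} Use the variables $(\log z,\varphi)$. In the growth phase the linearized system is triangular, with diagonal entries $0$ and at most $-c_\delta$, up to an integrable term $O(z)$. Its flow is bounded. Across $[\sigma_0,\sigma_1]$ it grows by at most $e^{C\delta\mu}$.

On $[\sigma_1,1/\delta]$ the vector field $\mathcal X=(k_\varphi,\sigma-k-zk_z)$ satisfies $|\mathcal X|\geq c_\delta$. This is clear if $|\sin\varphi|\geq1/2$ or $\cos\varphi\leq-0.8$. If $\cos\varphi\geq0.8$, it follows from $k_z<0$ and \eqref{eq:good}. Write a variation as $\alpha\mathcal X+\alpha'\mathcal X^\perp$. The corresponding variation of $y$ is $y'=\pm z|\mathcal X|^2\alpha'$. Since $\mathcal X$ solves the linearized system up to $O(1/\mu)$,
\[
|\dot\alpha|\leq C_\delta(|\alpha'|+|\alpha|/\mu),\qquad|\dot y'|\leq C_\delta z(|\alpha|+|\alpha'|)/\mu .
\]
Thus $|\alpha|+\sqrt\mu\,|y'|/z(\sigma_1)$ grows at the rate $C_\delta/\sqrt\mu$, and the flow is bounded by $e^{C_\delta\sqrt\mu}$.

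In the full system, the variations of the conserved quantities act as sources, that of $|a_3|^2-|a_4|^2$ being divided by $z$. The remaining phases are found by integration. Since $z(s')\leq C_\delta e^{C\delta\mu}z(s)$ for $s'\leq s$, the bounds persist with a further factor $e^{C\delta\mu}$ and polynomial factors.

For $\sigma\geq1/\delta$ we use \eqref{eq:normal}. If $\xi+i\xi'$ is the variation of $\log B$, then
\[
|\dot\xi|\lesssim\sigma^{-4}(|\xi|+|\xi'|),\qquad|\dot\xi'|\lesssim|\xi|+\sigma^{-4}|\xi'| .
\]
So $|\xi|+\sigma^{-2}|\xi'|$ grows at the rate $C\sigma^{-2}$, in total by $e^{C\delta\mu}$. As $\delta$ is arbitrary, the first bound in (i) follows.

For $\sigma\leq-1/2$, the function $\log A$ is affine in $s$ up to $O(z)$, and its derivatives have polynomial bounds. At later times the vector field has bounded derivatives in logarithmic coordinates. Differentiating the equation and using Duhamel's formula inductively proves the rest of (i). Finally, $\frac d{ds}\log|B_3|=O(|\sigma|^{-\infty})$ by \eqref{eq:normal}. Differentiating this in the parameters and integrating, we obtain (ii) from (i).
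\end{proof}

Call $\mu=\mu(n)$ \emph{slow} if $\mu/\log g\to\infty$ while each of the countably many bounds $e^{o(\mu)}$ above is $g^{o(1)}$. This holds whenever $\mu/\log g$ tends to infinity slowly enough. Then $e^{-\mu/C}$ is negligible and $\log Z$ is tame.

\begin{lem}\label{lem:create}
Let waves $1,2$ of our list and two new waves $3,4$ form a quartet for which $\mu=g^2/(2|\kappa|)$ is slow. Let $E'\Subset E$ be balls. Suppose that near $E$ each incoming intensity either vanishes or equals $\rho^0_j+\cO(g^{-c})$, with constants $\rho_j^0\simeq1$ and $0<\rho_1^0\leq\eta\rho_2^0/2$. Fix $0<\ell<c_0\rho^0_1/2$. Put $R=e_1+e_2-e_3-e_4$, and assume \eqref{eq:far} for $|t-t_0|\leq g^{-2/5}$ and all harmonics outside $\bigcup_j(e_j+\Z R)$.

Then, for some $\gamma'>0$, the incoming state is attained by a solution on $[t_0-g^{\gamma'-1},t_0+g^{-2/5}]$, with new tubes starting from $E$. Up to small terms, its final state is
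\[
b_3'=\sqrt{\mathcal Z},\quad b_4'=u_1u_2\sqrt{\mathcal Z},\quad b_j'=u_j\sqrt{|b_j|^2-\mathcal Z}\ \ (j=1,2),\quad S_3'=0,\quad S_4'=S_1+S_2,
\]
everything else being unchanged. Here $\sqrt{\mathcal Z}$ is a tame function of $(x,|b(x)|^2)$ supported in $E$, and $\mathcal Z\leq2\ell+o(1)$. On $E'$, the function $\mathcal Z$ equals a constant in $[\ell,2\ell]$ that depends on the state only through $\rho^0$. Lemma~\ref{lem:match} applies at both ends. Several disjoint balls can be treated simultaneously, each with its own quartet.
\end{lem}

\begin{proof}
\emph{Step 1: the seed.} Take the last $\varkappa$ with $Z(\rho^0,\varkappa)=2\ell$, and the first later one with $Z=\ell$. Between them the mean value theorem gives $\varkappa_0$ with $|\partial_\varkappa Z|\gtrsim\ell$. By Lemma~\ref{lem:ode}(ii) and the implicit function theorem, there is a tame function $\varkappa_1(\rho)$ on $|\rho-\rho^0|\leq g^{-c/2}$ with $Z(\rho,\varkappa_1(\rho))=Z(\rho^0,\varkappa_0)$. Let $0\leq\zeta\leq1$ be a cutoff supported inside $E$ and equal to one on $E'$. Define
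\[
\varkappa(x)=\zeta\,\varkappa_1(|b|^2)+(1-\zeta)\varkappa_+,\qquad\mathcal Z=Z(|b|^2,\varkappa(x)).
\]
This is negligible where $\zeta=0$, and we cut it off there.

\emph{Step 2: the interval $|t-t_0|\leq g^{\gamma'-1}$, with $\theta=1+\gamma$.} Add wave $3$ to the list, with $S_3=0$, and take $\omega=0$ in \eqref{eq:four}. In $\sigma$ we freeze $\nabla S$ at its initial value, at a cost that fits in the remainder. On $E$, consider $A(\pm\mu\sigma;|b|^2,\varkappa(x))$, rotated by the symmetries of \eqref{eq:ode} so that initially $A_j=b_j$ for $j\neq3,4$. The modification of $\sigma$ in Lemma~\ref{lem:ode} causes a negligible error, so we make it in \eqref{eq:four} as well. As $|s|\leq2g^{\gamma'}$, we can choose $\gamma'<\gamma$ so small that $A=\cO(1)$ and that the linearized flow is $\cO(g^\gamma)$.

Write $a_j=A_j(1+\tilde a_j)$, and divide each harmonic with $m_3\neq0$ by $|A_3|$. Every term in the equation for such a harmonic contains a factor of the same kind. The logarithmic derivatives of $|A_3|$ cost no more than ordinary derivatives. Hence the remainder in \eqref{eq:four} is $|A_j|\,\cO(g^{1/3})$. In Duhamel's formula for $\tilde a$, the source is $\cO(g^{1/3})+g\,\cO(\tilde a^2)$, and the integral gains $g^{-1+C\gamma}$. A contraction gives $\tilde a=\cO(g^{-1/2})$.

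Outside the support of $\zeta$ we argue in the same way with $a_3=a_4=0$ and additive perturbations. There $A$ is a pure rotation and its linearized flow grows linearly. The equations are local in $x$ and their fixed points are unique, so the two constructions agree where they overlap. At the initial time all harmonics with $m_3\neq0$ are negligible.

\emph{Step 3: the remaining interval, with $\theta=1$.} Let $t_+=t_0+g^{\gamma'-1}$. Add wave $4$, choosing $S_4(t_+)$ so that $R\cdot\phi=0$ at $t_+$. For unknown amplitudes $B_j(t,x)$, define $\cU$ and $S$ by
\[
\Psi_\sigma\bigl((e^{i\phi_i}B_i)_i\bigr)_j=\sum_{l\in\Z}\cU_{e_j+lR}\,e^{i(e_j+lR)\cdot\phi},\qquad
D_{k_j}S_j=-\bar\omega_j(|B|^2,1/\sigma),
\]
with $\sigma$ frozen as in Step 2. For $m=e_j+lR$, the Fourier coefficients of \eqref{eq:ode} and \eqref{eq:normal} give
\[
i(\partial_t\sigma)\,\partial_\sigma\cU_m=g(l\sigma-m\cdot\bar\omega)\cU_m+gF_m(\cU).
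\]
Since $\nabla(R\cdot S)=0$ at $t_+$, we have $d_m=l\sigma+l(t-t_0)\cO(g^{C\gamma})$. Moreover, $\sigma\cU_m=\cO(1)$ for $l\neq0$, and $g(t-t_0)/\sigma=\cO(1)$. Therefore, apart from the terms containing $Y_j=D_{k_j}B_j$, the residual of $\cU$ in \eqref{eq:profile} is $\cO(g^{C\gamma})$ for these harmonics. For the other harmonics it is $\cO(g)$, and $d_m^{-1}=\cO(g^{-2/3})$.

Now write $U=\cU+V$ with $V_{e_j}=0$, as in \eqref{eq:correction}. The unit equations give $Y$ as $\cO(g^{C\gamma})$ plus terms of the order of $gV$. The non-unit equations give $gV$ as $\cO(g^{1/3})$ plus $(d_m-m\cdot\bar\omega)^{-1}=\cO(g^{-\gamma'})$ times terms of the order of $(Y,gV)$. No factor $g^\gamma$ is lost in these last terms, since $\theta=1$. The dependence through $(B,S)$ gains $g^{1/3-2/5+C\gamma}$. We impose the initial condition $\Psi_\sigma(B)_j+\sum_lV_{e_j+lR}=a_j$ at $t_+$. This is a contraction on $(Y,gV)=\cO(g^{1/3})$. After substituting $\phi_4=m_*\cdot\phi-R\cdot\phi$, Lemma~\ref{lem:match} joins the result to Step 2, with $\mathcal P$ consisting of $m_*$ and the unit harmonics.

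At the final time, $U_{e_j}$ differs from $\Psi_\sigma^{-1}(A)_j|_{t=t_+}$ by a small term. By \eqref{eq:normal}, the latter equals $e^{i\vartheta_j}b_j'$, where $\vartheta_j=\cO(g^{C\gamma})$ is real and $e^{i\vartheta_j}=\cO(1)$. We absorb $\vartheta_j/g$ in $S_j$.
\end{proof}

\section{Construction of the cascade}\label{sec:cascade}

Fix a time $T$, and write $\tau=T-t$ and $\tau_j=2^{-j}$. Let $\chi_j(t)=\chi(\tau/\tau_j)$, where $\chi\in C_c^\infty(1/2,2)$ is real and $\sum_{j\in\Z}\chi_j^2=1$. A function $\ve$ is \emph{admissible} if
\begin{equation}\label{eq:admissible}
\ve(t)=\sum_{j\geq1}\ve_j\chi_j(t)^2,\qquad0\leq\ve_j\leq\tau_j .
\end{equation}
For a large irrational number $L$, put
\[
\lambda=2^{10}L,\qquad\rho_*=(2L\lambda)^{\frac2{p-1}},\qquad\beta=\frac{\log2}{\log(L\lambda)} .
\]
This section is devoted to the following result.

\begin{thm}\label{thm:approx}
Assume \eqref{eq:super} and let $L$ be large. There is $\bar\tau>0$ such that for every admissible $\ve$ there is a function $v$ on $\{0<\tau\leq\bar\tau\}$, supported in $B(1)$, continuous and piecewise smooth in time, with
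\begin{gather}
i\partial_tv+\Delta v=F(v)+\ve G(v)+f,\qquad\|f(t)\|_{H^k}\leq C_k\tau^k\quad\text{for all }k,\label{eq:approx}\\
\|\partial_x^\alpha v\|_{L^\infty}\leq C_\alpha\tau^{-1-|\alpha|},\qquad
\|v\|_{L^\infty}\simeq\tau^{-\frac{1+\beta}{p-1}},\qquad
\|v\|_{L^{d(p-1)/2}}\gtrsim\tau^{-\frac\beta{p-1}} .\label{eq:vbounds}
\end{gather}
All constants are independent of $\ve$.
\end{thm}

Consecutive stages are related by
\begin{equation}\label{eq:change}
x'=L(x-2k_*t),\qquad t'=L\lambda(t-t_*),\qquad u=\sqrt{\rho_*}\,e^{i(k_*\cdot x-|k_*|^2t)/\hbar}u',
\end{equation}
with $k_*$ and $t_*$ chosen below. This turns \eqref{eq:rescaled} at level $n$ into \eqref{eq:rescaled} at level $n+1$, and the wave vector $k_*+\lambda k$ into $k$.

\subsection{The wave vectors}

A stage begins with waves $k_1,\dots,k_J$, called \emph{inputs}, which undergo a finite sequence of transfers. Four of the inputs are called \emph{beams}. There are two kinds of transfer.
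\begin{itemize}
\item \emph{Ladder transfers.} Each beam starts a chain of transfers, in which wave $4$ of one transfer is wave $1$ of the next. Waves $2$ and $3$ are new inputs each time, called \emph{ladder waves}. The four chains end at vectors $r_1,\dots,r_4$.
\item \emph{Feeding transfers.} Each beam and each ladder wave is wave $3$ of a prescribed number $O(\rho_*)$ of transfers. Waves $1$ and $2$ are new inputs each time, and wave $1$ is called \emph{weak}.
\end{itemize}
All feeding transfers take place before the ladder transfers. We call this system the \emph{network}. Each of its waves is a resonant harmonic of the inputs.

The amplifications are modeled on the following vectors in $\R^3\subset\R^d$:
\[
\hat r_1=2\be_1,\quad\hat r_2=\be_1+\be_3,\quad\hat r_3=2\be_2,\quad\hat r_4=\be_2-\be_3,\quad\hat s_1=\be_1,\quad\hat s_2=\be_2,\quad\hat s_3=0 .
\]
The triples $(\hat r_1,\hat r_2,\hat s_1)$, $(\hat r_3,\hat r_4,\hat s_2)$ and $(\hat s_1,\hat s_2,\hat s_3)$ satisfy the orthogonality in \eqref{eq:quartet}. Their fourth vertices are $\hat s_1^*=2\be_1+\be_3$, $\hat s_2^*=2\be_2-\be_3$ and $\hat s_3^*=\be_1+\be_2$. We will use the following open condition, which the model satisfies:
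\begin{equation}\label{eq:skew}
\text{the lines $s_1s_1^*$ and $s_2s_2^*$ are skew, and neither contains $s_3^*$.}
\end{equation}

\begin{lem}\label{lem:vectors}
Let $C_1\geq10^4$ be a sufficiently large constant, and then let $L$ be large.
\begin{enumerate}
\item[(i)] There is a network whose inputs lie in $B(25)$ and are $3000/L$-separated, with $r_i=C_1\lambda(10^3\be_1+\hat r_i)+O(1)$. Its waves are the only resonant harmonics of the inputs.
\item[(ii)] There is $k_*=10^3C_1\lambda\be_1+O(1)$, and for each $j\leq J$ there are $s_1,s_2$ and $s_3=k_*+\lambda k_j$, such that
\begin{equation}\label{eq:three}
(r_1,r_2,s_1,s_1^*),\qquad(r_3,r_4,s_2,s_2^*),\qquad(s_1,s_2,s_3,s_3^*)
\end{equation}
satisfy the first two conditions of \eqref{eq:quartet}. After subtracting $k_*$ and dividing by $C_1\lambda$, these vectors are within $1/10$ of the model, and \eqref{eq:skew} holds. The only resonant harmonics of the list of all $r_i$ and all $s_i$ are its members, the $s_i^*$, and the images of the waves of the network under $k\mapsto k_*+\lambda k$.
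\end{enumerate}
\end{lem}

\begin{proof}
(i) We choose the beams, then the ladder pairs, and then the feeding pairs. Each pair is drawn from a measure on the quadric $(k_1-k_3)\cdot(k_2-k_3)=0$. This measure will have mass $\gtrsim1$ and two marginals of bounded density, uniformly in $L$.

Start the $i$-th beam within distance one of $20\upsilon$, where $\upsilon$ is the unit vector toward its goal. Let $k_1$ be its current vector, and $k_1^\perp$ the component orthogonal to $\upsilon$. Use the measure $|k_1|\,\delta\bigl((k_1-k_3)\cdot(k_2-k_3)\bigr)\,dk_2\,dk_3$, restricted to
\[
|k_3|\leq\tfrac1{10},\qquad1\leq|k_2-k_3|\leq2,\qquad(k_2-k_3)\cdot k_1^\perp\leq-\tfrac12|k_1^\perp| .
\]
Both partial gradients of the constraint have size $\simeq|k_1|$, so the measure has the stated properties as long as $|k_1^\perp|\leq4$ and $|k_1|\geq19$. These conditions persist, because
\[
|k_4^\perp|^2\leq|k_1^\perp|^2-|k_1^\perp|+4,\qquad|k_4|^2-|k_1|^2=|k_2|^2-|k_3|^2\in[\tfrac12,5].
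\]
The goal is therefore reached, up to $O(1)$, in $O(L^2)$ steps. For a feeding pair, let $k_1-k_3$ and $k_2-k_3$ have uniformly distributed orthogonal directions, and lengths uniformly distributed in $[1,2]$.

By \eqref{eq:super}, the number of inputs satisfies
\[
J\lesssim L^2\rho_*\simeq L^{2+\frac4{p-1}}=o(L^d).
\]
So the balls of radius $3000/L$ about the earlier inputs have total volume $o(1)$. At each step a set of choices of positive measure avoids them.

Almost every choice keeps the inputs affinely independent over the countable field $\mathbb Q(L)$. Almost every choice also avoids each resonance that does not hold identically on the quadric. Let a harmonic have coefficients $(a,b)\neq0$ on the new pair $(k,k')$, and let $m_0$ be its remaining part. Then
\begin{equation}\label{eq:Omega}
\Omega=(a^2-a)|k|^2+(b^2-b)|k'|^2+2ab\,k\cdot k'+2k_{m_0}\cdot(ak+bk')+\text{const}.
\end{equation}
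If this vanishes on the irreducible quadric, it is a multiple of its equation. If the multiple is zero, then $(a,b)$ is $(1,0)$ or $(0,1)$, and $k_{m_0}=0$. Otherwise, comparing coefficients gives $(a,b)=(1,1)$ and $k_{m_0}=-k_3$ for a feeding pair, and $(a,b)=(1,-1)$ and $k_{m_0}=k_1$ for a ladder pair. By independence, $m_0$ is determined by $k_{m_0}$ and the sum of its entries. So the harmonic is one of the two new inputs, or wave $4$. Adding a beam is the case $b=0$ with no constraint.

(ii) Consider a harmonic of the $r_i$ and the $k_*+\lambda k_j$, with coefficients $n_i$ and $m_j$, and put $a=\sum m_j$. As a function of $k_*$,
\[
\Omega=(a^2-a)|k_*|^2+2k_*\cdot\Bigl(a\sum n_ir_i+(a-1)\lambda k_m\Bigr)+\text{const}.
\]
This vanishes identically only if $n=0$ or $m=0$, and these cases are covered by (i). So almost every $k_*$ creates no other resonance. It also makes these vectors affinely independent over $\mathbb Q$, since $\lambda$ is irrational and the inputs are independent over $\mathbb Q(L)$.

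Now add the pairs $(s_1,s_2)$ one at a time. They lie on the spheres with diameters $r_1r_2$ and $r_3r_4$, whose centers we call $o_1$ and $o_2$, subject to $(s_1-s_3)\cdot(s_2-s_3)=0$. By \eqref{eq:skew}, at the model this constraint is a submersion on each sphere separately. For large $C_1$ and $L$ it thus defines a connected analytic hypersurface near the model. On it, each $s_i$ covers an open part of its sphere, and with $s_i$ fixed the other vector covers an open part of a $(d-2)$-sphere. In particular, almost every choice preserves independence.

Suppose that \eqref{eq:Omega}, with $(k,k')=(s_1,s_2)$, vanishes on this hypersurface. On the second sphere it is an affine function of $s_2$, with gradient $2b((b-1)o_2+as_1+k_{m_0})$. This gradient must be parallel to $s_1-s_3$ for all $s_1$. Therefore
\[
b\neq0\ \Longrightarrow\ k_{m_0}=(1-b)o_2-as_3,\qquad\text{and likewise}\qquad a\neq0\ \Longrightarrow\ k_{m_0}=(1-a)o_1-bs_3 .
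\]
If $ab\neq0$, independence forces $a=b=1$, which gives $s_3^*$. If $b=0$, then $\Omega=(a^2-1)|s_1-o_1|^2$, which gives $s_1$ or $s_1^*$. The case $a=0$ is symmetric. Hence almost every choice works.
\end{proof}

\subsection{The quadratic phases}

We place the transfers, in their order, at distinct times in $(0,L^{-2})$. For every $j$, the three quartets \eqref{eq:three} have the times $t_1,t_2,t_3$, and the stage ends at $t_*$, where
\[
t_3=\frac{10}{|k_*|},\qquad t_2=t_3-L^{-3},\qquad t_1=t_3-2L^{-3},\qquad t_*=t_3+\frac1{200\lambda}.
\]
Let $\mu_i=N^i\log g$ for $i=1,2,3$. Here $N=N(n)\to\infty$ so slowly that all constant multiples of the $\mu_i$ are slow, for the compact range of intensities used in Subsection~\ref{subsec:stage}.

\begin{lem}\label{lem:phases}
The polynomials $q$ can be chosen so that every transfer is a quartet with rate $g^{5/3}$, and the $i$-th quadruple in \eqref{eq:three} is a quartet with rate $\kappa_{ij}g^2/\mu_i$. For each $i$, the constants $\kappa_{i1},\dots,\kappa_{iJ}$ are linearly independent over $\mathbb Q$. Moreover, \eqref{eq:change} carries the waves $s_3$ to the inputs of the next stage.
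\end{lem}

\begin{proof}
Let $\mathcal Q$ be the space of real polynomials of degree at most two in $(t,x)$, and let $\mathcal Q_k$ be the kernel of $D_k$ in $\mathcal Q$. Identify the dual of $\mathcal Q$ with the polynomials of degree at most two in $(\partial_t,\nabla)$. The annihilator of an intersection of spaces $\mathcal Q_k$ then consists of the elements of the ideal generated by the corresponding $D_k$. Affinely independent vectors give linearly independent $D_k$. Hence
\[
\mathcal Q_k+\mathcal Q_{k'}=\ker D_kD_{k'},\qquad\mathcal Q_k+\mathcal Q_{k'}+\mathcal Q_{k''}=\mathcal Q
\]
for three vertices of a rectangle. Also,
\begin{equation}\label{eq:onto}
\mathcal Q_{s_3^*}+(\mathcal Q_{s_1}\cap\mathcal Q_{s_1^*})+(\mathcal Q_{s_2}\cap\mathcal Q_{s_2^*})=\mathcal Q .
\end{equation}
Indeed, an element of the annihilator is $D_{s_3^*}P$ with $\deg P\leq1$. By \eqref{eq:skew}, $P$ lies in both prime ideals $(D_{s_i},D_{s_i^*})$, $i=1,2$, and so $P=0$.

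With $y^i=x-2r_it$, set
\[
q_{r_1}=\frac{g^2}{\mu_1}y^1_1y^1_3,\qquad q_{r_3}=\frac{g^2}{\mu_2}y^3_2y^3_3,\qquad q_{r_2}=q_{r_4}=0 .
\]
Go through the transfers in reverse order. At each of them three of the four polynomials are still free, so \eqref{eq:quartet} can be solved. This determines the input polynomials for every $n$. Through \eqref{eq:change}, it also determines each $q_{s_3}$, whose constant term we reduce modulo $2\pi$.

For the first quadruple in \eqref{eq:three}, we can solve \eqref{eq:quartet} for $q_{s_1},q_{s_1^*}$ exactly when
\[
2\kappa=D_{s_1}D_{s_1^*}q_{r_1}=4\frac{g^2}{\mu_1}(\xi_1\xi'_3+\xi_3\xi'_1),\qquad\xi=s_1-r_1,\quad\xi'=r_2-s_1 .
\]
This is a nonconstant analytic function of $s_1$ on its sphere. So almost every choice in Lemma~\ref{lem:vectors}(ii) makes the $\kappa_{1j}$ independent. The second quadruple is treated in the same way. We may still add an element of $\mathcal Q_{s_i}\cap\mathcal Q_{s_i^*}$ to $q_{s_i}$ and subtract it from $q_{s_i^*}$, for $i=1,2$. By \eqref{eq:onto}, the third quadruple can then be given any rate.
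\end{proof}

\subsection{Matching consecutive stages}\label{subsec:stage}

We assign a level $\ell_j$ and a radius $R_j$ to each input. The level is $\eta/4$ for weak waves and $1$ otherwise. The radius is $1$ for weak waves that feed a beam, $2$ for beams, $3$ for the other weak waves, and $4$ for all remaining inputs. A state at $t=0$ is \emph{standard} if, for some constants $\rho_j\in[\ell_j,2\ell_j]$,
\[
\operatorname{supp}b_j\subset B(R_j+\tfrac12),\qquad|b_j|^2\leq2\ell_j+o(1),\qquad|b_j|^2=\rho_j+\cO(g^{-c})\ \text{ on }B(R_j).
\]

Put $\ell'=4\rho_*/c_0$ and $\ell''=4\ell'/\eta$. A wave that is fed $N'$ times has intensity between $1+N'\eta/4$ and $2+N'\eta/2$ near the origin, up to $o(1)$, and the upper bound holds everywhere. We choose the numbers of feeding transfers so that:
\begin{itemize}
\item beams $1$ and $3$ reach an intensity of at least $4\ell''/c_0$;
\item beams $2$ and $4$ are at least $2/\eta$ times more intense than beams $1$ and $3$;
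\item the ladder waves are at least $2/\eta$ times more intense than all beams.
\end{itemize}
These numbers are $O(\rho_*)$, as assumed in Lemma~\ref{lem:vectors}.

\begin{prop}\label{prop:stage}
There is a family of standard states, each attained by a solution of \eqref{eq:profile} on $[0,t_*]$, with the following property. At $t_*$ the solution is a sum of three pieces with separated supports. Under \eqref{eq:change}, one piece becomes the initial profile of the next stage. The other two extend as solutions until time $T$. In the units of their own stage, they stay at distance at least $5$ from each other and from all later stages.
\end{prop}

\begin{proof}
We first run one stage from an arbitrary standard state, joining the intervals by Lemma~\ref{lem:match}.

\emph{The transfers.} Until $t=L^{-2}$ the tubes move by $O(1/L)$. Our radii and levels therefore give the intensity hypothesis of Lemma~\ref{lem:transfer} at each transfer. To check the detunings, put $\Theta_\alpha=g^{5/3}(t-t_\alpha)^2$ for the transfer $\alpha$. By Lemma~\ref{lem:vectors}(i), a resonant non-unit harmonic $m$ of the current waves is a future or a past wave $k$ of the network. A future wave is $k_1+k_2-k_3$, where $k_2,k_3$ are current and $k_1$ is current or future. A past wave is $k_4-k_2+k_3$, where $k_2$ is current and $k_3,k_4$ are current or past. By induction and \eqref{eq:quartet},
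\[
m\cdot q=q_k\pm\sum_\alpha\Theta_\alpha,\qquad\Lambda_m=\pm2g^{5/3}\sum_\alpha(t-t_\alpha),
\]
where the sum is nonempty and contains only future or only past transfers. There is no cancellation. So Lemma~\ref{lem:flight} applies at distance at least $g^{-2/5}$ from the times $t_\alpha$, and \eqref{eq:far} holds during each transfer.

By the time $t_1-L^{-3}$, the waves $r_i$ have traveled a distance close to $20$, and all other waves are still in $B(5)$. These slow waves form one piece. We continue it by Lemma~\ref{lem:flight}.

\emph{The amplifications.} For $|t-t_3|\leq3L^{-3}$, the centers of the four fast tubes are within $1/20$ of $2k_*t_3$, and all tubes move by $O(L^{-2})$. Put $x_j=2k_*t_3-k_j/100$. These points are $30/L$-separated, and near them the four intensities are constant up to $\cO(g^{-c})$. At $t_1,t_2,t_3$ we apply Lemma~\ref{lem:create} to the quartets \eqref{eq:three}, with balls centered at $x_j$ and the following data:
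\[
\begin{array}{c|ccc}
\text{new wave}&\text{radius of }E'&\text{radius of }E&\ell\\\hline
s_1&9/L&10/L&\ell'\\
s_2&7/L&8/L&\ell''\\
s_3&R_j/L&(R_j+\frac13)/L&\rho_*\ell_j
\end{array}
\]
The hypotheses on the intensities hold by construction. By Lemma~\ref{lem:vectors}(ii), every resonant harmonic is one of those listed there plus an integer combination of the vectors $R$ of the quartets \eqref{eq:three}. Its detuning is
\[
\Lambda'+2g^2\sum_{i=1}^3\frac{t-t_i}{\mu_i}\sum_jl_{ij}\kappa_{ij},\qquad l_{ij}\in\Z .
\]
Here $\Lambda'=0$, except for future waves of the next network, for which $|\Lambda'|\simeq g^{5/3}$ until $t_*$. Those involve several indices $j$, so their support is empty until $t_3+L^{-3}$. Coefficients $l_{ij}$ occur only once the $i$-th amplification has begun. The $\kappa_{ij}$ are independent and $\mu_1\ll\mu_2\ll\mu_3$, so the smallest $i$ with some $l_{ij}\neq0$ dominates. This verifies \eqref{eq:far} during the amplifications. It also verifies the hypotheses of Lemma~\ref{lem:flight} between and after them, if we divide the last flight at $t_3+L^{-3}$.

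At $t_*$ all waves $s_3$ are centered at $2k_*t_*$. After \eqref{eq:change} they form a standard state. Every other fast wave has a vector at distance at least $C_1\lambda/2$ from $k_*$. For $t\geq t_*$ its tube is thus at distance at least $C_1/200-3$ from $2k_*t$. These waves form the third piece, which keeps moving away from $B(5)$. We continue it by Lemma~\ref{lem:flight}. A stage occupies a ball of radius $O(C_1)$ in its own units, so all later stages stay within $O(C_1/L)$ of $2k_*t$. This proves the separation.

\emph{The fixed point.} The constants $\rho_j$ of the new state depend only on those of the old one. We fix them inductively for all $n\geq n_0$. Let $\cT$ be the resulting map on families of standard states, including the shift $n\mapsto n+1$. Let $\cT_0$ be the composition of the explicit formulas in Lemmas~\ref{lem:flight}, \ref{lem:transfer} and~\ref{lem:create}, with the interactions regarded as instantaneous. These formulas are tame, so $\cT-\cT_0$ is small.

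Under $\cT_0$, the new amplitudes on $B(1)$ do not depend on the state. The new amplitudes elsewhere depend only on the old intensities on $B(1/2)$. The new phases $S_j$ depend only on the old intensities. Hence $\cT_0^3$ is constant. Its value $X_0$ is a fixed point of $\cT_0$, and it is tame, as we see by starting from a tame state with exactly constant intensities on $B(R_j)$. Thus $\cT$ preserves the ball $X_0+\cO(g^{-c})$, and $\cT^3$ is a contraction there. Its unique fixed point is fixed by $\cT$. Lemma~\ref{lem:match} shows that the full profiles agree at $t_*$.
\end{proof}

\subsection{Assembly}\label{subsec:assembly}

The error of a discarded piece is negligible in $n$, but it does not yet vanish at time $T$. We correct this with a locality estimate, which will be used again in Section~\ref{sec:blowup}.

\begin{lem}\label{lem:local}
Let $i\partial_ty+\Delta y=\mathcal Vy$ on an interval of length $\tau$, with $\mathcal V$ real. Suppose that $y$ is supported in $E$ at one endpoint, and that $\|\partial^\alpha y\|_{L^2}\leq C_\alpha M^{|\alpha|}$ throughout, where $M\geq1$. Then, for $R\geq1$ and every $k$,
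\[
\|y\|_{L^2(\operatorname{dist}(x,E)\geq R)}\leq C_k(M\tau/R)^k .
\]
\end{lem}

\begin{proof}
Take cutoffs $\zeta_i$ at scale $R$ that vanish on $E$, equal one at distance $R$ from $E$, and satisfy $\zeta_i=1$ on $\operatorname{supp}\zeta_{i+1}$. The mass identity and interpolation give, for any $N$,
\[
\bigl|\tfrac d{dt}\|\zeta_{i+1}y\|_{L^2}\bigr|\lesssim R^{-1}\|\nabla(\zeta_iy)\|_{L^2}\lesssim MR^{-1}\|\zeta_iy\|_{L^2}^{1-1/N}.
\]
Thus $\|\zeta_iy\|_{L^2}\lesssim(M\tau/R)^{a_i}$, where $a_0=0$ and $a_{i+1}=1+(1-1/N)a_i\to N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Take the stages $n\geq n_0$ of Proposition~\ref{prop:stage}, arranged so that they accumulate at $T$, with level $0$ as the physical variables. Stage $n$ has length scale $L^{-n}$, time scale $(L\lambda)^{-n}$, frequency $O(\lambda^n)$ and intensity scale $\rho_*^n$. Let $\tilde\tau=(L\lambda)^n\tau$ be the remaining time in its units. The true coefficient in \eqref{eq:rescaled} is $\rho_*^{-n}\ve$. We take for $\tilde\ve$ its product with a cutoff that equals one for $\tilde\tau\geq1/g$ and vanishes for $\tilde\tau\leq1/(2g)$. By \eqref{eq:admissible}, $\tilde\ve=\cO(g^{-20d})$ uniformly, if $L$ is large.

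We sum \eqref{eq:ansatz} by Borel's procedure. The resulting functions are bounded, together with all their derivatives $(\hbar\partial_x)^\alpha$. They solve \eqref{eq:rescaled} with negligible errors and have negligible jumps at finitely many times. We remove each jump by linear interpolation over a time $1/g$. Where $\tilde\tau\geq1/g$ we have $\tau\geq g^{-C}$, so these errors are $O(g^{-1}\tau^k)$ for every $k$.

Consider a discarded piece $y$ for $\tilde\tau\leq1/g$. Let $y_1$ be the exact solution, with the true coefficient, that equals $y$ at $\tilde\tau=1/g$. As long as $y_1$ is bounded, Gronwall's inequality and the tame product estimate give
\[
\|(\hbar\partial)^\alpha y_1\|_{L^2}\leq C_\alpha,\qquad\|y_1-y\|_{L^2}\lesssim g^{-19d}.
\]
Interpolation gives $\|y_1-y\|_{L^\infty}\ll1$, so these bounds hold up to $T$. Apply Lemma~\ref{lem:local} in the time variable $\hbar t$, with $M=1/\hbar$. It shows that $y_1(T)$ is negligible at distance $1/2$ from the support of $y$. Cut it off between the distances $1/2$ and $1$, and solve backward from $T$. By the same estimates, the resulting solution $y_2$ differs negligibly from $y_1$. By Lemma~\ref{lem:local} again, it is $O(\tilde\tau^k)$ for every $k$ beyond the distance $3/2$. We replace $y$ by $y_2$, cut off between the distances $3/2$ and $2$, and remove the negligible jump at earlier times. Since $\tilde\tau\leq1/g$, we have $\tau\geq\tilde\tau^C$. So the new error is also $O(g^{-1}\tau^k)$ in every Sobolev norm.

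Let $v$ be the sum of all the pieces. Their supports are disjoint and, for large $n_0$, contained in $B(1)$. Summing the errors gives \eqref{eq:approx}. During stage $n$ we have $\tau\simeq(L\lambda)^{-n}$ and $2^n\simeq\tau^{-\beta}$. In its own units, the function of that stage is bounded and supported in a fixed ball. Its mass is $\simeq1$, since this is so initially and mass is conserved up to negligible terms. Hence
\[
\|v\|_{L^\infty}\simeq\rho_*^{n/2}=(2L\lambda)^{\frac n{p-1}},\qquad
\|v\|_{L^{d(p-1)/2}}\gtrsim\rho_*^{n/2}L^{-\frac{2n}{p-1}}=2^{\frac{11n}{p-1}} .
\]
All amplitudes and frequencies present are $O(\tau^{-1})$, and \eqref{eq:vbounds} follows.
\end{proof}

\section{Blow-up for the exact equation}\label{sec:blowup}

We now remove the terms $\ve G(v)$ and $f$ from \eqref{eq:approx}. From the construction of $v$ we use only the statement of Theorem~\ref{thm:approx}.

\subsection{Functional setting}

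Let $\cD h$ be the solution of $(i\partial_t+\Delta)y=h$ with $y(T)=0$. We use the local smoothing estimate of \cite{CS,Sjolin,Vega} and its dual. For $\zeta\in C_c^\infty$, $s\in\R$ and time intervals of length at most one, they state that
\begin{equation}\label{eq:smoothing}
\|\zeta e^{it\Delta}y\|_{L^2_tH^{s+1/2}}\lesssim\|y\|_{H^s},\qquad
\|\cD(\zeta h)\|_{L^\infty_tH^{s+1/2}}\lesssim\|h\|_{L^2_tH^s}.
\end{equation}

Exponents denoted by $C$ depend only on $d$ and $p$. Put
\[
M_j=\tau_j^{-A},\qquad K_j=M_j^A,\qquad\ve_j=\tau_j^{N_j},
\]
where $A$ is so large that $\tau_j^{-C}\leq M_j^{1/100}$ and $M_j^C\leq K_j^{1/100}$ for the exponents that occur. The integers $N_j$ satisfy $1\leq N_j\leq j$ and $0\leq N_{j+1}-N_j\leq1$, and they tend to infinity slowly. We only use $j\geq j_0$, with $j_0$ large.

Several terms below are $O(\tau^k)$ for every $k$, with constants that do not depend on $(N_j)$. This includes $f$, by the uniformity in Theorem~\ref{thm:approx}. We let $N_j$ grow so slowly that these terms are $O(\ve^2)$. We also require that constants depending on an index $r\leq N_j$ be at most $\tau_j^{-1}$.

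Let $I_j=\{\tau_{j+1}\leq\tau\leq\tau_j\}$. On $I_j$ we write $M,K$ for $M_j,K_j$, and we use the norm
\[
\|y\|_j^2=\sum_{|\alpha|\leq d}K_j^{-2|\alpha|}\|\partial^\alpha y\|_{L^2}^2 .
\]
It satisfies $\|yy'\|_j\lesssim K^{d/2}\|y\|_j\|y'\|_j$ and $\|y\|_j\lesssim\|y\|_{j+1}$. Note also that $\tau_j^3\leq\ve_{j+1}/\ve_j\leq2^{-N_j}$. Hence neighboring indices change $\ve_j$ by a factor of at most $\tau^{-C}$, and all sums over later indices below converge geometrically.

The unknown is a source $h$, vanishing for $\tau>\tau_{j_0}$, in the set
\[
\mathcal B=\bigl\{h:\ \|h\|_{L^2(I_j;\|\cdot\|_j)}\leq\ve_jM_j^{-3d}\ \text{ for all }j\geq j_0\bigr\}.
\]
For $h\in\mathcal B$, define $e$ and $W$ by
\[
(i\partial_t+\Delta-|v|^{p-1})e=h,\qquad e(T)=0,\qquad W=-\tfrac4{p+1}\re(\bar ve).
\]
The potential is real, and its commutators with $K^{-|\alpha|}\partial^\alpha$ are $O(\tau^{-C}/K)$. The energy estimate therefore gives
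\begin{equation}\label{eq:e}
\|e(t)\|_j\lesssim\tau_j^{1/2}\ve_jM_j^{-3d}\qquad\text{on }I_j .
\end{equation}
The function $W$ is chosen so that the real-linear derivative of $F$ satisfies
\begin{equation}\label{eq:key}
F'(v)e=|v|^{p-1}e-WG(v).
\end{equation}

Expand $W$ in a Fourier series on $[-\pi,\pi]^d$. Keep the $n_j\simeq M_j^d$ modes with $|l|\leq M_j$, and mollify in time at the scale $M_j^{-3}$. This gives a real function $W_j=\sum_lW_{j,l}(t)e^{il\cdot x}$. By \eqref{eq:smoothing} and Duhamel's formula, the omitted modes gain $\tau^{-C}M^{-1/2}$ over \eqref{eq:e} in $L^2_t$. By the equations for $e$ and $v$, a time derivative of the retained modes costs $\tau^{-C}M^2$. Hence
\begin{equation}\label{eq:W}
\Bigl\|\Bigl(W-\sum_i\chi_i^2W_i\Bigr)G(v)\Bigr\|_{L^2(I_j;\|\cdot\|_j)}\lesssim\ve_jM_j^{-3d-1/3}.
\end{equation}
Put $z_{j,l}=n_jW_{j,l}/(2\ve_j)$. Near the support of $\chi_j$ we have $|\partial_t^rz_{j,l}|\lesssim_r\tau^{-C}M^{3r-2d}$.

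\subsection{The incoming waves}

We now construct waves whose averaged intensity on $B(1)$ is close to $\ve+W$. For each $\iota=(j,l)$ with $|l|\leq M_j$, choose a unit vector $\omega_\iota\perp l$, and put $\xi_\iota=K_j\omega_\iota$. We proceed in order of increasing $j$, and require the line $\R\omega_\iota$ to make an angle of at least $M_i^{-2d}$ with each earlier line of index $(i,l')$. This is possible because $d\geq3$: on a great circle in $l^\perp$, the excluded set has length $O(\sum_{i\geq j_0}M_i^{-d})$. Let $\mathcal C_\iota$ be the $5$-neighborhood of the double cone of aperture $K_j^{-1/2}$ about $\R\omega_\iota$. For distinct indices with $i\leq j$,
\begin{equation}\label{eq:cones}
\mathcal C_{(i,l')}\cap\mathcal C_{(j,l)}\subset B(K_i^{1/4}).
\end{equation}

Let $\zeta=1$ on $B(3)$, with support in $B(4)$. Put $s=t-x\cdot\omega_\iota/(2K_j)$, $\xi=\xi_\iota$ and $\xi'=\xi+l$, and define
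\begin{align*}
w^a_\iota=\sqrt{\ve_j/n_j}\;\chi_j(s)\,e^{i(\xi\cdot x-|\xi|^2t)}\Bigl[&\zeta\bigl(x-2\xi(t-s)\bigr)\\
&+z_{j,l}(s)\,e^{i(l\cdot x-|l|^2(t-s))}\,\zeta\bigl(x-2\xi'(t-s)\bigr)\Bigr].
\end{align*}
This is a sum of two free plane waves, with frequencies $\xi$ and $\xi'$, each multiplied by an envelope that moves with its group velocity. Every spatial derivative of the envelopes is $O(\sqrt{\ve_j})$. The support lies in $\mathcal C_\iota$ and has volume $O(K_j)$. On $B(1)$ we have $t-s=O(1/K_j)$, and therefore
\begin{equation}\label{eq:intensity}
\sum_\iota|w_\iota^a|^2=\ve+\sum_i\chi_i^2W_i+O(\ve_j\tau^{-C}M^{-4d})\qquad\text{on }I_j\times B(1).
\end{equation}
The same bound holds for the derivatives $K^{-|\alpha|}\partial^\alpha$ of the remainder.

Let $w_\iota$ solve \eqref{eq:nls}, and let $w^0_\iota$ solve the free equation, both with the value $w_\iota^a(T)$ at time $T$. These data are small in $H^d$, so $w_\iota$ exists for $\tau\leq1$ and
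\begin{equation}\label{eq:cubic}
\|w_\iota-w_\iota^0\|_{H^d}\leq\ve_j^{3/2}K_j^C .
\end{equation}
Each Schwartz seminorm of $w_\iota$ is at most $\sqrt{\ve_j}$ times a fixed power of $K_j$. Since $N_j\to\infty$, the sum $w=\sum w_\iota$ is bounded in $\mathcal S$, and $\|w\|_{C^d}\leq1$ for large $j_0$.

We need two localization properties. First, expand $e^{-i\tau\Delta}$ on the envelopes by Taylor's formula. Up to terms whose sum is $O(\tau^k)$ in $H^d$ for every $k$, the wave $w^0_\iota$ is supported in the support of $w^a_\iota$. On $B(2)$ its envelopes differ from those of $w_\iota^a$ by $O(\sqrt{\ve_j}/K_j)$.

Second, call $\iota$ \emph{old} if $\tau<\tau_j/4$, and \emph{new} otherwise. For old $\iota$, the support of $w^a_\iota$ lies in $\{x\cdot\omega_\iota\geq K_j\tau_j/2\}$, within distance $O(M_j)$ of $\R\omega_\iota$. In the Galilean frame of $\xi_\iota$, each derivative of $w_\iota$ costs only $M_j$. Lemma~\ref{lem:local} with $R=M_j^2$ and interpolation show that, again up to $O(\tau^k)$,
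\begin{equation}\label{eq:old}
\text{an old $w_\iota$ is supported in }\mathcal C_\iota\setminus B(K_j^{1/2}).
\end{equation}

The waves are scattered by $v$, and this requires two corrections. Let $Q(y)$ be the quadratic term in the Taylor expansion of $F(v+y)$. It is supported in $B(1)$, and its coefficient of $|y|^2$ is $G(v)$. Put
\[
Q'=Q\Bigl(\sum w_\iota^a\Bigr)-G(v)\sum|w^a_\iota|^2,\qquad w^2=\cD Q' .
\]

\begin{lem}\label{lem:correctors}
On $I_j$ we have $\|w^2\|_j\lesssim\ve_jK^{-1/3}$. Moreover, there is a function $w^1$ such that $y=w^1+\sum_{\mathrm{new}}w^0_\iota$ satisfies $\|y\|_j\leq\sqrt{\ve_j}K^C$ and, in $L^2(I_j;\|\cdot\|_j)$,
\[
(i\partial_t+\Delta)w^1=F'(v)y+O(\ve_j^{3/2}),\qquad Q(y)=Q\Bigl(\sum w^a_\iota\Bigr)+O(\ve_jK^{-1/4}).
\]
Up to $O(\ve_j^{3/2})$, the function $y$ is supported in the union of the new $\mathcal C_\iota$.
\end{lem}

\begin{proof}
We use the elementary bound
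\begin{equation}\label{eq:modulated}
\|e^{i\xi\cdot x}a\|_{H^{-1/2}}\lesssim|\xi|^{-1/2}\|a\|_{L^2}+|\xi|^{-1}\|\nabla a\|_{L^2}.
\end{equation}
On $I_j$, the function $Q'$ is a sum of $O(M^{2d})$ terms of this form. Their frequencies $\pm\xi_\iota\pm\xi_{\iota'}$ have size $\gtrsim KM^{-2d}$, and each derivative of an envelope costs $M$. The second estimate in \eqref{eq:smoothing} gives the bound on $w^2$.

Fix $\iota=(i,l)$. Let $y_0=w_\iota^0$ while $\iota$ is new, and $y_0=0$ afterward. Define $y_{r+1}=\cD(F'(v)y_r)$. All $y_r$ vanish while $\iota$ is old. Since $F'(v)y$ is a combination of $y$ and $\bar y$, we have inductively $y_r=\sum_\pm e^{\pm i\xi_\iota\cdot x}y_r^\pm$. By \eqref{eq:vbounds}, \eqref{eq:modulated} and the first estimate in \eqref{eq:smoothing}, each step gains $\tau_i^{-C}K_i^{-1/2}$ locally. Hence
\[
\|\partial^\alpha y_r^\pm\|_{L^2_tL^2(B(2))}+\tau_i^C\|\partial^\alpha y^\pm_{r+1}\|_{L^\infty_tL^2}\leq C_{r,\alpha}M_i^{|\alpha|}K_i^{-r/3}\sqrt{\ve_i}.
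\]
Let $w^1$ be the sum of the $y_r$ over $1\leq r\leq N_i$ and over all $\iota$. The equation for $w^1$ telescopes. The remainder is the sum of the terms $F'(v)y_{N_i}$, which is $O(\ve_j^{3/2})$. In $Q(y)-Q(\sum w_\iota^a)$, each product has a factor that gains $K^{-1/3}$ in $L^2_t$. We bound the other factor in $L^\infty$ by Sobolev embedding for its envelope. This and the number of terms cost $M^C$.

Finally, $y_{r+1}(t)$ is a superposition of free waves emitted from $B(1)$ at times $t'$, with frequencies $\pm\xi_\iota$. Apply Lemma~\ref{lem:local} in their Galilean frames, with $R=1+M_i^2|t-t'|$. It shows that they are $O(M_i^{-k})$ outside $\mathcal C_\iota$, for every $k$.
\end{proof}

\subsection{Fixed point and regularity}

We seek the exact solution in the form
\[
u=v+w+w^1+w^2+e .
\]

\begin{prop}\label{prop:exact}
For large $j_0$ there is $h\in\mathcal B$ for which $u$ solves \eqref{eq:nls} on $\{0<\tau\leq\tau_{j_0}\}$. This solution is continuous with values in $\mathcal S(\R^d)$, and $u-v$ is bounded in $H^d$.
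\end{prop}

\begin{proof}
The function $u$ solves \eqref{eq:nls} if and only if $h=\mathcal N(h)$, where
\[
\mathcal N(h)=F(u)-F(v)-\ve G(v)-f-\sum_\iota F(w_\iota)-(i\partial_t+\Delta)w^1-Q'-|v|^{p-1}e .
\]
We estimate this in $L^2(I_j;\|\cdot\|_j)$. Write $u=v+y+w^{\mathrm{old}}+e'$, where $w^{\mathrm{old}}$ is the sum of the old waves. By \eqref{eq:cubic} and Lemma~\ref{lem:correctors}, $e'=e+O(\ve_jK^{-1/3})$. By \eqref{eq:cones} and \eqref{eq:old}, the old waves have supports disjoint from each other and from that of $v+y$, up to $O(\ve_j^{3/2})$. The terms that are cubic in $y$, the terms that contain $ye'$ or $(e')^2$, and the terms $F(w_\iota)$ with $\iota$ new are all $O(\ve_j^{3/2}K^C)$. Therefore
\[
F(u)=F(v)+F'(v)y+Q(y)+\sum_\iota F(w_\iota)+F'(v)e+F'(w^{\mathrm{old}})e+O(\ve_jK^{-1/4}).
\]
Inserting Lemma~\ref{lem:correctors}, \eqref{eq:intensity} and \eqref{eq:key}, we find
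\[
\mathcal N(h)=\Bigl(\sum_i\chi_i^2W_i-W\Bigr)G(v)+F'(w^{\mathrm{old}})e+O(\ve_j\tau^{-C}M^{-4d}).
\]
The first term is estimated by \eqref{eq:W}. The second is $O(\tau_j\ve_jM_j^{-3d})$, by \eqref{eq:e} and the $C^d$ bound on the waves. So $\mathcal N$ maps $\mathcal B$ into itself when $j_0$ is large.

Give $\mathcal B$ the product of the weak topologies. It is then convex, compact and metrizable. If $h$ converges in $\mathcal B$, then $e(t)$ converges weakly in $H^d$ for each $t$, hence locally uniformly. Consequently the functions $z_{j,l}$ converge smoothly, the waves and their corrections converge, and $\mathcal N(h)$ converges in distributions, hence in $\mathcal B$. The Schauder--Tychonoff theorem gives a fixed point.

It remains to prove regularity. Call a function \emph{flat} in a norm if that norm is $O(\tau^k)$ for every $k$. The function $\tilde e=u-v-w$ is flat in $H^d$, and
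\[
\tilde e=\cD F(\tilde e)+\cD\bigl[F(v+w+\tilde e)-F(v+w)-F(\tilde e)\bigr]+\cD\mathcal R,
\]
where $\mathcal R=F(v+w)-F(v)-\sum F(w_\iota)-\ve G(v)-f$. By the support properties above, $\mathcal R$ is flat in $H^d$. Each Schwartz seminorm of $\mathcal R$ and of $v+w$ is bounded by a power of $\tau^{-1}$. By interpolation, $\mathcal R$ is flat in every Schwartz seminorm.

Suppose that $\tilde e$ is flat in $H^k$ for some $k\geq d$. Every monomial in the bracket contains both $v+w$ and $\tilde e$, up to conjugation. So the bracket is flat in $H^k$ with any polynomial weight. Summing \eqref{eq:smoothing} over unit cubes shows that the last two terms are flat in $H^{k+1/2}$. The Picard iteration for the remaining term $\cD F(\tilde e)$ converges in $H^d$, and the tame product estimate keeps it flat in $H^{k+1/2}$. Thus $\tilde e$ is flat in every Sobolev space. It solves a Schr\"odinger equation with the smooth real potential $|\tilde e|^{p-1}$, a Schwartz source and zero final datum. Weighted energy estimates, by induction on the power of the weight, show that $\tilde e$ is continuous with values in $\mathcal S$.
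\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Take $u$ from Proposition~\ref{prop:exact}, and translate time so that $T=\tau_{j_0}$. Then $u_0=u(0)$ is a Schwartz function. By uniqueness in $C_tH^d$, the function $u$ is the solution of \eqref{eq:nls} with this datum. Since $u-v$ is bounded in $H^d\subset L^2\cap L^\infty$, the last two estimates in \eqref{eq:vbounds} hold for $u$ as $t\uparrow T$. Together with the embedding $\dot H^{s_c}\subset L^{d(p-1)/2}$, this proves \eqref{eq:rate}. In particular, $T$ is the maximal time of existence. Finally, $\beta=\log2/\log(2^{10}L^2)$ tends to zero as $L\to\infty$.
\end{proof}

\end{document}
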